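\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\theoremstyle{plain}
\newtheorem{Thmf}{Th\'eor\`eme}
\newtheorem{Corf}[Thmf]{Corollaire}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\numberwithin{equation}{section}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Groups Acting on the Line]
{Division Rings For Groups Acting On The Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Malcev asked whether the group algebra of a left orderable group always
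embeds in a division ring.  We show that it does, in characteristic
zero, whenever the group acts on the real line by increasing
homeomorphisms with locally indicable point stabilizers.  In particular
this holds for the group of all increasing $C^1$ diffeomorphisms of the
line.  This extends theorems of Dubrovin and of Jaikin-Zapirain and
L\'opez-\'Alvarez.  For a countable group and complex coefficients, the
division ring is the residue ring of a local ring of operators
affiliated to the group von Neumann algebra.

\begin{center}
\textbf{Corps gauches pour les groupes agissant sur la droite}
\end{center}

\textbf{R\'esum\'e } --
Nous r\'epondons affirmativement \`a la question de Malcev, en
caract\'eristique nulle, pour les groupes d'hom\'eomorphismes croissants
de la droite dont les stabilisateurs sont localement indicables.  Ceci
s'applique \`a tout groupe de diff\'eomorphismes croissants de classe
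$C^1$.
\end{abstract}

\keywords{left orderable group, division ring, affiliated operator,
Malcev--Neumann series}

\subjclass{Primary: 16S34; Secondary: 16K40, 20F60, 22D25, 37E05}

\maketitle

\textbf{Version fran\c{c}aise abr\'eg\'ee } --
Malcev a demand\'e si l'alg\`ebre d'un groupe ordonnable \`a gauche se
plonge toujours dans un corps gauche.  En caract\'eristique nulle, la
r\'eponse est positive pour les groupes localement indicables
\cite{jzla}.  Nous montrons qu'il suffit d'imposer cette condition aux
stabilisateurs d'une action sur la droite.
\begin{Thmf}
Soient $k$ un corps commutatif de caract\'eristique nulle et $G$ un
groupe agissant sur $\R$ par hom\'eomorphismes croissants.  Si le
stabilisateur de chaque point est localement indicable, alors $kG$ se
plonge dans un corps gauche.
\end{Thmf}
\begin{Corf}
La m\^eme conclusion vaut pour tout groupe de diff\'eomorphismes
croissants de classe $C^1$ de $\R$.
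\end{Corf}
Le point essentiel consiste \`a transporter les solutions d'un
syst\`eme lin\'eaire en s\'eries de Malcev--Neumann \`a support born\'e
dans l'anneau des op\'erateurs affili\'es, en respectant l'ordre \`a
une erreur de petit rang pr\`es.

\section{Introduction} \label{Sintroduction}

For a group $G$, the group algebra $\C G$ acts by left multiplication
on the Hilbert space $L^2(G)$ and generates the group von Neumann
algebra $W(G)$.  The closed densely defined operators affiliated to
$W(G)$ form a ring $U(G)$ \cite{ber}, and we write $D(G)$ for the
division closure of $\C G$ in this ring.  When $G$ is free, Linnell
proved that $D(G)$ is a division ring \cite{div}.  Later, building on
\cite{duchreut}, he described its elements by a finite rank condition
\cite{rat}.  Behind these results lies an older question: for which $G$
does $\C G$ embed in a division ring at all?

A group is \emph{left orderable} if it has a total order invariant
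under left multiplication.  For a countable group this amounts to
having a faithful action on $\R$ by increasing homeomorphisms.  If the
order is also invariant under right multiplication, then Malcev
\cite{malcev} and Neumann \cite{neumann} showed that the formal series
with well-ordered support form a division ring.  Malcev asked whether
the group algebra of every left orderable group embeds in a division
ring \cite[Problem 1.6]{kourovka}.  This is recorded as open in
\cite{fisherng} and \cite{md}.  Such a group algebra is always a
domain, but \cite{md} shows that in positive characteristic a group
algebra can be a domain without embedding in a division ring.

Two earlier theorems are closest to ours.  Dubrovin \cite{dubrovin}
obtained an embedding under two assumptions: the stabilizer of each
Dedekind cut of $G$ has an Ore domain as its group ring, and the
normalizer of the positive cone is cofinal in $G$.  His method also
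treats the universal cover of $\mathrm{SL}_2(\R)$; see
\cite{gratersperner}.  The other theorem concerns \emph{locally
indicable} groups, that is, groups in which every nontrivial finitely
generated subgroup maps onto $\Z$.  These groups are left orderable,
and Jaikin-Zapirain and L\'opez-\'Alvarez \cite{jzla} proved that
$D(G)$ is then a division ring.  Embeddings are also known for several
classes defined geometrically, among them torsion-free $3$-manifold
groups \cite{fsp} and, over $\C$, torsion-free subgroups of hyperbolic
groups \cite{bmm}.  Our main result is the following.

\begin{Thm} \label{Tmain}
Let $k$ be a field of characteristic zero, and let the group $G$ act on
$\R$ by increasing homeomorphisms.  If the stabilizer of every point is
locally indicable, then $kG$ embeds in a division ring.
\end{Thm}

The action need not be faithful.  A left orderable group whose group
algebra is an Ore domain is amenable \cite[Appendix]{bartholdi}, and
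hence locally indicable \cite{morris}.  So over fields of
characteristic zero, Theorem \ref{Tmain} weakens the first of
Dubrovin's assumptions and removes the second.  The remaining
hypothesis holds automatically for differentiable actions.

\begin{Cor} \label{Cmain}
Let $G$ be a group of increasing $C^1$ diffeomorphisms of $\R$.  More
generally, let $G$ be a group of increasing homeomorphisms of $\R$
whose one-sided germs at every point are $C^1$ with nonzero derivative.
Then $kG$ embeds in a division ring for every field $k$ of
characteristic zero.
\end{Cor}

These groups can be far from locally indicable.  They include the lifts
to $\R$ of all groups of orientation preserving $C^1$ diffeomorphisms
of the circle, and the finitely generated simple left orderable groups
of \cite{hydelodha} and \cite{mbt}.

When $G$ is countable and $k = \C$, we shall construct a local ring
$\cO$ with $\C G \subseteq \cO \subseteq U(G)$ whose maximal ideal
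meets $\C G$ in $0$.  Its residue ring $K(G)$, which is defined in
terms of the action, is the required division ring.  The matrices which
become invertible over $K(G)$ can be described without reference to the
construction.  For $x,y \in \R$, let $G_x$ be the stabilizer of $x$.
Set $E(x,y) = gD(G_x) \subseteq U(G)$ if $gx = y$, and $E(x,y) = 0$ if
$y \notin Gx$.  Let $S^x$ be the set of families $m = (m(y))_{y \in
\R}$ with $m(y) \in E(x,y)$ whose support is well ordered.  This is a
$\C G$-module under the rule $(gm)(gy) = g\,m(y)$.  If $G_x = 1$, it is
the usual module of Malcev--Neumann series.

\begin{Prop} \label{Pmain}
Let $G$ be as in Theorem \ref{Tmain}, and suppose that $G$ is countable
and fixes no point of $\R$.  Let $z \in \R$ and $A \in \M_n(\C G)$.
Then $A$ is invertible over $K(G)$ if and only if it is injective on
$(S^z)^n$.  In that case it is also injective on $L^2(G)^n$.
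\end{Prop}

We do not settle Malcev's problem for arbitrary left orderable groups
or in positive characteristic, and we do not prove that $D(G)$ itself
is a division ring for the groups in Theorem \ref{Tmain}.

Here is the plan of the proof.  A rational expression over $\C G$ has
an expansion in $S^x$, and we want the first term of this expansion to
dominate the corresponding operator in $U(G)$.  The obstacle is that
infinitely many terms may cancel before the first surviving term is
reached.  Each such cancellation accumulates at a point $z$ and is
governed by $G_z$.  Without an Ore condition on $\C G_z$ we cannot
clear denominators there.  Instead we show that elements of $D(G_z)$
are finite sums up to an error of small rank, provided that random
coefficients are allowed (Lemma \ref{Lrank}).  An induction on order
types then transfers all linear relations between bounded series to
$U(G)$, in a way which nearly respects the order (Lemma \ref{Lapprox}).

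The idea of using series together with stabilizers of cuts is
Dubrovin's.  The induction in Lemma \ref{Lrank} is a version of one due
to Hughes \cite{hughes}, developed in \cite{dhs} and \cite{jzla}.

\section{Notation, Terminology and Assumed Results} \label{Snotation}

Rings have a 1 and modules are left modules.  Except in the proofs of
Theorem \ref{Tmain} and Corollary \ref{Cmain}, $G$ will be a countable
group acting on $\R$ by increasing homeomorphisms with locally
indicable stabilizers.  For $H \le G$ we write $H_x = H \cap G_x$.  We
assume two results.

\begin{Thm}[\cite{jzla}] \label{Tjzla}
If $H$ is a locally indicable group, then $D(H)$ is a division ring.
\end{Thm}

\begin{Thm}[\cite{thurston}] \label{Tthurston}
The group of germs at $0$ of increasing $C^1$ diffeomorphisms of $\R$
which fix $0$ is locally indicable.
\end{Thm}

For $H \le G$ we regard $D(H)$ as a subring of $U(G)$, and we put $D_x
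= D(G_x)$.  If $gx = y$, then $E(x,y) = gD_x = D_yg$.  Thus
$E(y,z)E(x,y) \subseteq E(x,z)$, and each nonzero element of $E(x,y)$
has an inverse in $E(y,x)$.  A tensor product $D(H) \otimes N$ with no
subscript is taken over $\C H$.

We shall enlarge $U(G)$ as follows.  Given a finitely generated
subgroup $K \le G$, a homomorphism $\phi \colon K \to \Z$ and an
integer $M \ge 1$, consider the set of maps $\xi \colon G \to \Z/M\Z$
with $\xi(kg) = \xi(g) + \phi(k)$ for all $k \in K$ and $g \in G$.
This set is a coset of a compact group, so it carries a Haar
probability measure.  The group $G$ acts by $(g\xi)(h) = \xi(hg)$ and
preserves the measure.  Let $\Omega$ be the product of these
probability spaces over the countably many triples $(K,\phi,M)$.  For
each triple, the indicator functions $e_j \in L^\infty(\Omega)$ of the
events $\xi(1) = j$ satisfy
\begin{equation} \label{Etower}
\sum_{j \in \Z/M\Z} e_j = 1, \qquad \int e_j = \frac1M, \qquad
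ke_jk^{-1} = e_{j+\phi(k)} \quad (k \in K).
\end{equation}
Let $\cM$ be the von Neumann algebra crossed product $L^\infty(\Omega)
\rtimes G$, with its trace $\tau$.  Let $\cU$ be the ring of operators
affiliated to $\cM$, so $U(G) \subseteq \cU$.  For $H \le G$, let
$\cA(H) \subseteq \cM$ be the ring of finite sums $\sum_{g \in H} a_gg$
with $a_g \in L^\infty(\Omega)$.  Put $\cA = \cA(G)$, and for $x,y \in
\R$ put
\[
\cA(x,y) = \Bigl\{ \sum a_gg \in \cA \Bigm| gx > y \text{ whenever }
a_g \ne 0 \Bigr\}.
\]
Then $\cA(y,z)\cA(x,y) \subseteq \cA(x,z)$.

The rank $\rk u$ of $u \in \cU$ is the trace of the projection onto the
closure of its range.  It satisfies $\rk(u+v) \le \rk u + \rk v$ and
$\rk(uv) \le \min(\rk u, \rk v)$.  It is $0$ only for $u = 0$, and it
is $1$ exactly when $u$ is invertible.  Hence $\rk(u-v)$ is a metric,
for which addition and multiplication are uniformly continuous.
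Closures in $\cU$, and the notation $\dist$, refer to this metric.

We write $\omega$ for the first infinite ordinal, and $\#$ and $\odot$
for the natural sum and product of ordinals.  These operations are
commutative, associative and distributive.  They are strictly
increasing in each variable, provided in the case of $\odot$ that the
other factor is nonzero.  A natural product of powers of $\omega$ is a
power of $\omega$.  The ordinals below $\omega^\alpha$ are closed under
$\#$, and those below $\omega^{\omega^\alpha}$ are closed under both
operations.  If two subsets of $\R$ are well ordered, of types $\theta$
and $\theta'$, then their union has type at most $\theta \mathbin{\#}
\theta'$, and the closure of the first is well ordered of type at most
$\theta + 1$.

Two further lemmas will be needed.  The first is the usual criterion
for a tensor to vanish.

\begin{Lem} \label{Ltensor}
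Let $N$ be a $\C H$-module and suppose $\sum_{i=1}^n d_i \otimes m_i =
0$ in $D(H) \otimes N$.  Then there are a column $w$ over $N$ beginning
with $m_1, \dots, m_n$, a matrix $C$ over $\C H$ and a row $e$ over
$D(H)$ such that $Cw = 0$ and $eC = (d_1, \dots, d_n, 0, \dots, 0)$.
\end{Lem}
\begin{proof}
Map a free module onto $N$ so that distinct basis elements $b_i$ go to
the $m_i$, and let $N'$ be the kernel.  By right exactness $\sum d_i
\otimes b_i$ comes from $D(H) \otimes N'$.  The finitely many elements
of $N'$ which occur give the rows of $C$.
\end{proof}

The second uses the wandering vector argument of prediction theory;
compare \cite{arveson} and \cite{zero}.

\begin{Lem} \label{Lwander}
Let $x_1, \dots, x_n \in \R$ and let $P = (P_{ij})$ be a matrix with
$P_{ij} \in \cA(x_j,x_i)$.  Then $I - P$ is invertible over $\cU$.
\end{Lem}
\begin{proof}
Write $\M_n(\cA) = \cA_- \oplus \cA_0 \oplus \cA_+$, where a term
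$a_gg$ in position $(i,j)$ is assigned according as $gx_j < x_i$, $gx_j
= x_i$ or $gx_j > x_i$.  Then $\cA_+\cA_+ \subseteq \cA_+$ and $\cA_+^*
= \cA_-$, while $\cA_0$ is a unital $*$-algebra.  The trace preserving
conditional expectation $\Phi$ onto the weak closure of $\cA_0$
vanishes on $\cA_+$ and $\cA_-$.

Put $T = I - P$, let $N$ be the closure of $T\cA_+$ in the Hilbert
space $L^2(\M_n(\cM))$, and let $\eta$ be the component of $T$
orthogonal to $N$.  Then $\Phi(\eta) = I$.  For $a \in \cA_+$ we have
$\eta a \in N$, so $\tau(\eta^*\eta a) = 0$.  Taking adjoints, the same
holds for $a \in \cA_-$.  Thus $\eta^*\eta - \Phi(\eta^*\eta)$ pairs to
zero with the weakly dense algebra $\M_n(\cA)$, and so $\eta^*\eta =
\Phi(\eta^*\eta) \ge \Phi(\eta)^*\Phi(\eta) = I$.  Since $\M_n(\cM)$ is
finite, $\eta$ is invertible over $\cU$.  If $p$ is a projection with
$pT = 0$, then $p\eta = 0$ and hence $p = 0$.  Therefore $T$ is
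invertible.
\end{proof}

\section{Proofs}

Our first aim is to approximate elements of $D(H)$ by finite sums when
$H$ is locally indicable.

\begin{Lem} \label{Lcut}
Let $K \le G$ be finitely generated and locally indicable.  Let $\phi
\colon K \to \Z$ be a surjection with kernel $N$, and let $\phi(t) =
1$.  Then $D(K)$ embeds in the skew Laurent series ring $D(N)((t))$,
compatibly with $D(N)$ and $t$.  If $d \in D(K)$ has components $d_i
\in D(N)t^i$, then $d$ lies in the closure of the subring of $\cU$
generated by $L^\infty(\Omega)$ and the $d_i$.
\end{Lem}
\begin{proof}
Take the $e_j$ of \eqref{Etower}.  They commute with $U(N)$, so $ue_j =
e_{j+i}u$ for $u \in D(N)t^i$.  Suppose $\sum_{|i| \le r} u_i = 0$ with
$u_i \in D(N)t^i$.  For $M > 2r$ we get $u_ie_j = e_{j+i}(\sum_l
u_l)e_j = 0$ for all $j$, so $u_i = 0$.  Hence $\sum_i D(N)t^i$ is a
skew Laurent polynomial ring over a division ring.  It is an Ore domain
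with $D(K)$ as its division ring of fractions, and this gives the
embedding.

Now write $qd = p$, where $q = \sum q_i \ne 0$ and $p = \sum p_i$ have
components only in degrees $|i| \le r$.  Put $d' = \sum_{a,b=0}^{M-1}
e_ad_{a-b}e_b$.  For $r \le a < M-r$ and $0 \le b < M$ we have
\[
e_aqd'e_b = \sum_i q_id_{a-i-b}e_b = p_{a-b}e_b = e_ape_b.
\]
So $e_a(qd'-p) = 0$ for these $a$, and $\rk(d'-d) = \rk(qd'-p) \le
2r/M$.  Let $M \to \infty$.
\end{proof}

\begin{Lem} \label{Lrank}
If $H \le G$ is locally indicable, then $D(H)$ lies in the closure of
$\cA(H)$.
\end{Lem}
\begin{proof}
Define \emph{expressions} recursively.  An expression is a formal sum
$X = t_1g_1 + \dots + t_ng_n$, where $g_j \in H$ and each $t_j$ is a
complex number times a possibly empty product of symbols $Y^{-1}$.
Here each $Y$ is an expression whose value in $D(H)$ is nonzero.
Assign ordinal weights by
\[
|X| = |t_1| \mathbin{\#} \cdots \mathbin{\#} |t_n|, \qquad
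|cY_1^{-1} \cdots Y_s^{-1}| =
\omega^{\omega^{|Y_1|}} \odot \cdots \odot \omega^{\omega^{|Y_s|}},
\]
the empty product being $1$.  Conjugating every group element in an
expression by a fixed $h \in H$ preserves its weight, and this allows
us to move group elements to the right in a product.  It follows that
every $d \in D(H)$ is the value of an expression.  Let $|d|$ be the
least weight of such an expression, with $|0| = 0$.  Then for $g,g' \in
H$,
\[
|d+d'| \le |d| \mathbin{\#} |d'|, \quad |dd'| \le |d| \odot |d'|,
\quad |d^{-1}| \le \omega^{\omega^{|d|}}, \quad |gdg'| = |d|.
\]
Call $X$ \emph{normalized} if $g_1 = 1$ in $X$ and in all its
subexpressions.  Working from the inside out, we can normalize an
expression without changing its weight, at the cost of multiplying its
value on the right by an element of $H$.

Let $X$ be normalized, and let $K$ and $\phi$ be as in Lemma
\ref{Lcut}, with $K \le H$ containing the group elements which occur in
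$X$.  Say that $X$ is \emph{mixed} if $\phi$ is nonzero on one of these
elements.  If $X$ is not mixed, its value lies in $D(N)$.  We claim
that if $X$ is mixed, then every component of its value has weight less
than $|X|$.

We argue by induction on $X$.  Suppose the subexpression $Y$ is mixed.
The components of $Y^{-1}$ lie in the ring generated by the components
of $Y$ and the inverse of the lowest nonzero one.  So they have weight
less than $\omega^{\omega^{|Y|}}$.  Hence if $t_j$ has a mixed factor,
each of its components is a finite sum of elements of weight less than
$|t_j|$.  Since $|t_j|$ is a power of $\omega$, the component itself
has weight less than $|t_j|$.  This proves the claim if some $t_j$ has
a mixed factor.  Otherwise every $t_j$ has its value in $D(N)$, and
$\phi(g_j) \ne 0 = \phi(g_1)$ for some $j$.  Each component of $X$ then
omits one of the terms $t_ig_i$, and again the claim follows.

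We now show by induction on $|d|$ that $d$ and $d^{-1}$ lie in the
closure of $\cA(H)$ for all $d \ne 0$.  We may assume that $d$ is the
value of a normalized expression of weight $|d|$.  Let $K$ be generated
by the group elements in this expression.  If $K = 1$, then $d \in \C$.
Otherwise choose a surjection $\phi \colon K \to \Z$.  By the claim and
induction, the closure of $\cA(H)$ contains the components of $d$ and
the inverse of the lowest nonzero one.  So it also contains the
components of $d^{-1}$.  Now apply Lemma \ref{Lcut}.
\end{proof}

Next we say what it means for an operator to carry $x$ beyond $y$.  Let
$F_0(x,y)$ be the set of elements $c(I-P)^{-1}b$, where $c$ is a row,
$P$ is a square matrix and $b$ is a column such that for some $x_1,
\dots, x_n \in \R$,
\[
b_i \in \cA(x,x_i), \qquad P_{ij} \in \cA(x_j,x_i), \qquad
c_j \in \cA(x_j,y).
\]
The inverse exists by Lemma \ref{Lwander}.  Let $F(x,y)$ be the closure
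of $F_0(x,y)$ in $\cU$.

\begin{Lem} \label{LF}
Each $F(x,y)$ is a subspace containing $\cA(x,y)$, and the following
hold.
\begin{enumerate}[\normalfont (i)]
\item $F(y,z)F(x,y)$, $E(y,z)F(x,y)$ and $F(y,z)E(x,y)$ are contained
in $F(x,z)$.
\item If $u \in F(x,x)$, then $1-u$ is invertible and $(1-u)^{-1} - 1
\in F(x,x)$.  In particular $\dist(1,F(x,x)) = 1$, and $E(x,y) \cap
F(x,y) = 0$.
\item If $x \le x'$, $y' \le y$ and $(x',y') \ne (x,y)$, then $E(x,y) +
F(x,y) \subseteq F(x',y')$.
\item If $u \in F(x,y)$ and $\epsilon > 0$, then $\dist(u,F(x',y')) <
\epsilon$ for all $(x',y')$ close enough to $(x,y)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Direct sums show that $F_0(x,y)$ is a subspace.  Its definition
involves finitely many strict inequalities, so each of its elements
lies in $F_0(x',y')$ for all nearby $(x',y')$.  This gives (iv).
Taking $P = 0$, $b = 1$ and $x_1$ slightly less than $x$, we get
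$\cA(x,y) \subseteq F_0(x,y)$.  The identities
\begin{gather*}
c'(I-P')^{-1}b' \, c(I-P)^{-1}b =
\begin{pmatrix} c' & 0 \end{pmatrix}
\begin{pmatrix} I-P' & -b'c \\ 0 & I-P \end{pmatrix}^{-1}
\begin{pmatrix} 0 \\ b \end{pmatrix}, \\
\bigl(1 - c(I-P)^{-1}b\bigr)^{-1} = 1 + c(I-P-bc)^{-1}b
\end{gather*}
give the first assertions of (i) and (ii) for $F_0$.  They pass to the
closure, because the invertible elements form a closed set on which
inversion is an isometry.

By Lemma \ref{Lrank}, each element of $E(x,y)$ is a limit of finite
sums $\sum a_gg$ in which every $g$ satisfies $gx = y$.  Such a sum can
be absorbed into $c$ or $b$, which proves the rest of (i).  It also
lies in $\cA(x',y')$ when $(x',y')$ is as in (iii).  Since $F_0(x,y)
\subseteq F_0(x',y')$, this proves (iii).  Finally, a nonzero $\ell \in
E(x,y) \cap F(x,y)$ would give $1 = \ell^{-1}\ell \in F(x,x)$.
\end{proof}

We say that $f \in \cU$ has \emph{leading term} $\ell$ at $x$ if for
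some $y$ we have $0 \ne \ell \in E(x,y)$ and $f - \ell \in F(x,y)$.

\begin{Lem} \label{Llead}
In this situation $f$ is invertible, and $f^{-1} - \ell^{-1} \in
F(y,x)$.  Moreover $\dist(f,F(x,y'))$ is $0$ for $y' < y$ and $1$ for
$y' \ge y$, so we may define $\rho_f(x) = y$.  If $f$ has a leading
term at every point of an open interval, then $\rho_f$ is strictly
increasing and continuous there.
\end{Lem}
\begin{proof}
We have $\ell^{-1}f \in 1 + F(x,x)$, so the first assertion follows
from Lemma \ref{LF}(i) and (ii).  If $y' < y$, then $f \in F(x,y')$ by
Lemma \ref{LF}(iii).  If $y' \ge y$ and $u \in F(x,y')$, then $f - u$
also has leading term $\ell$, so it has rank $1$.

If $x' > x$, then $f \in F(x',y)$, so $\rho_f(x') > y$.  For
continuity, first let $y' < y$.  By Lemma \ref{LF}(iv) we have
$\dist(f,F(x',y')) < 1$ for $x'$ near $x$, and so $\rho_f(x') > y'$.
Now let $y' > y$.  Then $f^{-1} \in F(y',x)$, so
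$\dist(f^{-1},F(y',x')) < 1$ for $x'$ near $x$.  If $f$ were in
$F(x',y')$, we would get $\dist(1,F(x',x')) < 1$.  Hence $\rho_f(x')
\le y'$.
\end{proof}

We now come to the main step, which is to carry series over to $U(G)$.
For $m \in S^x$, write $m > y$ if $\supp m \subseteq (y,\infty)$.
Write $m|_{>t}$, $m|_{\le t}$ and $m|_{<t}$ for the truncations of $m$.
The same notation applies entrywise to columns.  For an ordinal $\alpha
\ge 1$ and $z \in \R$, put
\begin{align*}
V_\alpha &= \{ m \in S^x \mid \supp m \text{ is bounded, of order type
less than } \omega^\alpha \}, \\
L_\alpha(z) &= \{ m \in S^x \mid m = m|_{<z}, \text{ and } m|_{\le t}
\in V_\alpha \text{ for all } t < z \}, \\
V_\alpha(z) &= V_\alpha \cap L_\alpha(z), \\
B_\alpha(z) &= \{ m \in V_\alpha \mid m = m|_{\le t} \text{ for some }
t < z \}.
\end{align*}
We add a superscript $x$ when necessary.  The first of these is a $\C
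G$-module and the others are $\C G_z$-modules, and we have $B_\alpha(z)
\subseteq V_\alpha(z) \subseteq L_\alpha(z) \subseteq V_{\alpha+1}$.
The module $V_1$ consists of the series with finite support.  Adding up
the terms gives a $\C G$-linear map $\sigma \colon V_1 \to U(G)$.

The support of an element of $V_{\alpha+1}$ consists of finitely many
consecutive blocks of type $\omega^\alpha$, followed by a set of
smaller type.  A block with supremum $y$ gives an element of
$L_\alpha(y)$.  Putting $T_\alpha(y) = L_\alpha(y)/V_\alpha(y)$, we
obtain
\begin{equation} \label{Etails}
V_{\alpha+1}/V_\alpha = \bigoplus_{y \in \R} T_\alpha(y), \qquad
B_{\alpha+1}(z)/B_\alpha(z) = \bigoplus_{y < z} T_\alpha(y).
\end{equation}
The sums are direct, as one sees by looking just below the largest $y$
which occurs in a relation.

Let $\alpha \le \beta$.  A $\C G$-linear map $\mu \colon V_\alpha \to
U(G)$ is \emph{$\beta$-admissible} if $\sum d_i\mu(m_i) = 0$ whenever
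\[
\sum d_i \otimes m_i = 0 \text{ in } D_z \otimes L_\gamma(z),
\]
where $z \in \R$, $1 \le \gamma < \beta$, $d_i \in D_z$ and $m_i \in
V_\alpha \cap L_\gamma(z)$.  Thus $\mu$ must respect even those
relations whose derivation uses series outside $V_\alpha$.  A
\emph{condition} on $V_\alpha$ is a triple $(m,y,\epsilon)$ with $m \in
V_\alpha$, $m > y$ and $\epsilon > 0$.  The map $\mu$ \emph{satisfies}
it if $\dist(\mu(m),F(x,y)) < \epsilon$.  By Lemma \ref{LF}(iii),
$\sigma$ satisfies every condition on $V_1$.

We shall prove three statements by simultaneous induction on $\gamma
\ge 1$.  Each is asserted for all $x,z \in \R$ and all $H \le G_z$.
\begin{enumerate}
\item[(A$_\gamma$)] Let $1 \le \alpha \le \gamma$, and let $\mathcal
{C}'$ be a finite set of conditions on $V_\gamma$.  Then there is a
finite set $\mathcal{C}$ of conditions on $V_\alpha$ with the following
property.  Every $\gamma$-admissible map on $V_\alpha$ satisfying
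$\mathcal{C}$ extends to a $\gamma$-admissible map on $V_\gamma$
satisfying $\mathcal{C}'$.

\item[(B$_\gamma$)] If $m_i \in V_1(z)$ and $\sum d_i \otimes m_i = 0$
in $D(H) \otimes L_\gamma(z)$, then $\sum d_i\sigma(m_i) = 0$.

\item[(C$_\gamma$)] Let $1 \le \alpha < \gamma$ and $\eta \in D(H)
\otimes B_{\alpha+1}(z)$.  Suppose the image of $\eta$ in $D(H) \otimes
L_\gamma(z)$ comes from $D(H) \otimes L_\alpha(z)$.  Then in $D(H)
\otimes B_{\alpha+1}(z)$ we have
\[
\eta = \eta' + \sum_j d_j\zeta_j,
\]
where $\eta'$ comes from $D(H) \otimes B_\alpha(z)$ and $d_j \in D(H)$.
Each $\zeta_j$ comes from an element of $D(H_{y_j}) \otimes
L_\alpha(y_j)$ which vanishes in $D(H_{y_j}) \otimes
L_{\gamma_j}(y_j)$, for some $y_j < z$ and $\alpha \le \gamma_j <
\gamma$.
\end{enumerate}

We begin with a consequence of the third statement.

\begin{Lem} \label{Ldescent}
Assume \textup{(C$_\gamma$)}.  Let $1 \le \alpha \le \gamma$, $H \le
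G_z$ and $\eta \in D(H) \otimes B_\gamma(z)$.  If the image of $\eta$
in $D(H) \otimes L_\gamma(z)$ comes from $D(H) \otimes L_\alpha(z)$,
then $\eta$ comes from $D(H) \otimes B_\alpha(z)$.
\end{Lem}
\begin{proof}
Take the least $\theta \ge \alpha$ such that $\eta$ comes from $D(H)
\otimes B_\theta(z)$, and suppose $\theta > \alpha$.  Tensor products
commute with directed unions, so $\theta = \theta' + 1$ with $\theta'
\ge \alpha$.  Apply (C$_\gamma$) with $\theta'$ in place of $\alpha$.
The $\zeta_j$ vanish in $D(H) \otimes B_\gamma(z)$, because
$L_{\gamma_j}(y_j) \subseteq B_\gamma(z)$.  So $\eta$ comes from $D(H)
\otimes B_{\theta'}(z)$, a contradiction.
\end{proof}

Now we construct admissible maps.

\begin{Lem} \label{LA}
If \textup{(A$_\gamma$)} and \textup{(C$_\gamma$)} hold for all $\gamma
< \beta$, then \textup{(A$_\beta$)} holds.
\end{Lem}
\begin{proof}
In this proof, admissible means $\beta$-admissible.  Let $1 \le \alpha
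< \beta$.  We first show that every admissible $\mu$ on $V_\alpha$
extends to an admissible map on $V_{\alpha+1}$.

Let $Z$ be a set of representatives for the $G$-orbits in $\R$.  For $z
\in Z$, let $Y_z' \subseteq Y_z$ be the images of $D_z \otimes
V_\alpha(z)$ and $D_z \otimes L_\alpha(z)$ in $D_z \otimes
\bigcup_{\gamma < \beta} L_\gamma(z)$.  Since $\mu$ is admissible, it
induces a $D_z$-linear map $Y_z' \to U(G)$.  Extend this in any way to
a $D_z$-linear map $\nu_z \colon Y_z \to U(G)$, and put
\[
\mu(gm) = g\,\nu_z(1 \otimes m) \qquad (g \in G,\ m \in L_\alpha(z)).
\]
By \eqref{Etails} this defines a $\C G$-linear extension of $\mu$ to
$V_{\alpha+1}$.  By construction and translation, it has the following
property for every $y \in \R$.
\begin{enumerate}
\item[$(*)$] If $m_i \in L_\alpha(y)$ and $\sum d_i \otimes m_i = 0$ in
$D_y \otimes L_\gamma(y)$, where $\alpha \le \gamma < \beta$, then
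$\sum d_i\mu(m_i) = 0$.
\end{enumerate}
To see that the extension is admissible, let $\sum d_i \otimes m_i = 0$
in $D_z \otimes L_\gamma(z)$, where $z \in \R$, $\gamma < \beta$ and
$m_i \in V_{\alpha+1} \cap L_\gamma(z)$.  If $\gamma \le \alpha$, then
$(*)$ applies.  Otherwise write $m_i = m_i' + m_i''$ with $m_i' \in
L_\alpha(z)$ and $m_i'' \in B_{\alpha+1}(z)$, and apply (C$_\gamma$) to
$\eta = \sum d_i \otimes m_i''$.  The map $d \otimes m \mapsto d\mu(m)$
kills each $\zeta_j$, by $(*)$ at $y_j$.  The remaining part $\sum d_i
\otimes m_i' + \eta'$ comes from $D_z \otimes L_\alpha(z)$ and vanishes
in $D_z \otimes L_\gamma(z)$.  So it is killed too, by $(*)$ at $z$.

Next let $\mathcal{C}'$ be a finite set of conditions on
$V_{\alpha+1}$.  We show that the $\nu_z$ can be chosen so that
$\mathcal{C}'$ is satisfied, provided $\mu$ satisfies a suitable finite
set $\mathcal{C}$ of conditions on $V_\alpha$.  Split the series in
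$\mathcal{C}'$ into blocks and translate by $G$.  The pieces lying in
$V_\alpha$ give conditions which we put in $\mathcal{C}$.  The $\nu_z$
are chosen independently, so it is enough to treat conditions
$(m_i,y_i,\epsilon)$, $1 \le i \le n$, with $0 \ne m_i \in
L_\alpha(z)$ for a single $z \in Z$.  Note that $y_i < z$.

Number the $m_i$ so that $m_1, \dots, m_s$ give a basis for the span of
all of them in $Y_z/Y_z'$.  Then for some $\gamma$ with $\alpha \le
\gamma < \beta$ there are relations
\[
1 \otimes m_i + \sum_{j \le s} d_{ij} \otimes m_j +
\sum_l d'_{il} \otimes n_{il} = 0 \quad \text{in } D_z \otimes
L_\gamma(z),
\]
where $n_{il} \in V_\alpha(z)$.  Let $w_i, C_i, e_i$ be given by Lemma
\ref{Ltensor} for the $i$th relation.  For $t < z$, the column $r_i =
C_i(w_i|_{>t}) = -C_i(w_i|_{\le t})$ has entries in $B_\gamma(z)$, and
\begin{equation} \label{Etrunc}
1 \otimes m_i|_{>t} + \sum_{j \le s} d_{ij} \otimes m_j|_{>t} +
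\sum_l d'_{il} \otimes n_{il}|_{>t} = e_i \otimes r_i
\end{equation}
in $D_z \otimes L_\gamma(z)$.  By Lemma \ref{Ldescent}, the element
$e_i \otimes r_i$ of $D_z \otimes B_\gamma(z)$ is the image of some
$\eta_i \in D_z \otimes B_\alpha(z)$.

Let $\delta > 0$.  We have $D_z \subseteq F(z,y_i)$ by Lemma
\ref{LF}(iii).  So by Lemma \ref{LF}(iv) there is $t' < z$ such that,
for every $i$, the $d'_{il}$ and the entries of $e_i$ are within
$\delta$ of $F(t',y_i)$.  The finitely many group elements occurring in
the $C_i$ fix $z$.  Hence we may choose $t \in (t',z)$ so close to $z$
that $r_i > t'$ for all $i$.  Put into $\mathcal{C}$ the conditions
$(m_i|_{\le t},y_i,\delta)$ and $(n_{il}|_{>t},t',\delta)$.  Also put
into $\mathcal{C}$ the conditions on $V_\alpha$ which (A$_\gamma$)
supplies for the conditions $(r,t',\delta)$ on $V_\gamma$, where $r$
runs through the entries of the $r_i$.

Suppose $\mu$ is admissible on $V_\alpha$ and satisfies $\mathcal{C}$.
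Then it is $\gamma$-admissible, so it has a $\C G$-linear extension
$\mu'$ to $V_\gamma$ satisfying the conditions $(r,t',\delta)$.  We use
$\mu'$ only to estimate the value of $\mu$ on $\eta_i$, which equals
$e_i\mu'(r_i)$.  The $m_j|_{>t}$ with $j \le s$ are independent modulo
$Y_z'$, so we may choose $\nu_z$ to vanish on them.  Applying $\nu_z$
to \eqref{Etrunc}, we find that the resulting extension satisfies
\[
\mu(m_i) = \mu(m_i|_{\le t}) - \sum_l d'_{il}\,\mu(n_{il}|_{>t}) +
e_i\mu'(r_i).
\]
The right side is a sum of terms each within $2\delta$ of $F(x,y_i)$.
The number of terms depends on neither $\delta$ nor $t$.  So the
conditions $(m_i,y_i,\epsilon)$ hold if $\delta$ is small enough.

Finally, fix $\alpha$.  We prove the assertion of (A$_\beta$) with
$V_\theta$ in place of $V_\beta$, by induction on $\theta \in
[\alpha,\beta]$.  The case $\theta = \alpha$ is trivial, and we have
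just done the successor step.  If $\theta$ is a limit ordinal, the
given conditions lie on some $V_{\theta'}$ with $\alpha \le \theta' <
\theta$.  Extend first to $V_{\theta'}$ by induction.  Then extend to
$V_\theta$ by the first part of the proof, taking unions at limit
ordinals.
\end{proof}

For the other two statements we need a way of changing the base point
$x$.  Let $H \le G_z$ and $y < z$.  Let $\lambda \colon L^x_\gamma(z)
\to D(H_y)$ be a $\C H_y$-linear map such that $\lambda(m) = 0$
whenever $y$ is not in the closure of $\supp m$.  Define
\begin{equation} \label{ELambda}
(\Lambda m)(hy) = h\,\lambda(h^{-1}m) \in E(y,hy) \qquad (h \in H),
\end{equation}
and let $\Lambda m$ vanish off $Hy$.  The support of $\Lambda m$ lies
below $z$ and is contained in the closure of $\supp m$.  Hence
$\Lambda$ is a well defined $\C H$-linear map $L^x_\gamma(z) \to
L^y_\gamma(z)$.

\begin{Lem} \label{LB}
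If \textup{(A$_\gamma$)} holds, and \textup{(B$_{\gamma'}$)} holds for
all $\gamma' < \gamma$, then \textup{(B$_\gamma$)} holds.
\end{Lem}
\begin{proof}
By hypothesis $\sigma$ is $\gamma$-admissible.  Let $d_i, m_i$ be as in
(B$_\gamma$) and put $f = \sum d_i\sigma(m_i)$.

First assume that $x < z$ and that every $\sigma(m_i)$ lies in $D(H)$.
Suppose $f \ne 0$, so $f^{-1} \in D(H)$.  Take $w, C, e$ from Lemma
\ref{Ltensor}, and let $e$ have $p$ entries.  As $D_z \subseteq
F(z,x)$, there is $t' < z$ such that the entries of $f^{-1}e$ are at
distance less than $1/(2p)$ from $F(t',x)$.  Choose $t < z$ above the
supports of the $m_i$, and so close to $z$ that $r = C(w|_{>t}) =
-C(w|_{\le t})$ satisfies $r > t'$.  By (A$_\gamma$), $\sigma$ extends
to a $\C G$-linear map $\mu$ on $V_\gamma$ such that the entries of
$\mu(r)$ are at distance less than $1/(2p)$ from $F(x,t')$.  Then
\[
1 = f^{-1}eC\mu(w|_{\le t}) = -f^{-1}e\,\mu(r).
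\]
So $\dist(1,F(x,x)) < 1$, contrary to Lemma \ref{LF}(ii).

In general we have $V_1(z) = \bigoplus_y \C H \otimes_{\C H_y} E(x,y)$,
where $y$ runs through representatives for the $H$-orbits in
$(-\infty,z)$.  Regard $\sum d_i \otimes m_i$ as an element of $D(H)
\otimes V_1(z)$, and let $\eta_y$ be its image in $D(H)
\otimes_{D(H_y)} E(x,y)$.  Then $f$ is the sum of the images of the
$\eta_y$ under multiplication, so it suffices to show that $\eta_y =
0$.  Let $\lambda_0 \colon E(x,y) \to D(H_y)$ be $D(H_y)$-linear, and
use $\lambda(m) = \lambda_0(m(y))$ in \eqref{ELambda}.  Then $\sum d_i
\otimes \Lambda m_i = 0$ in $D(H) \otimes L^y_\gamma(z)$.  The case
already treated gives
\[
(1 \otimes \lambda_0)(\eta_y) = \sum d_i\sigma(\Lambda m_i) = 0.
\]
Since $D(H_y)$ is a division ring and $\lambda_0$ is arbitrary, $\eta_y
= 0$.
\end{proof}

The last statement is proved in a similar way, with germs in place of
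coefficients.

\begin{Lem} \label{LC}
If \textup{(B$_\gamma$)} holds, and \textup{(C$_{\gamma'}$)} holds for
all $\gamma' < \gamma$, then \textup{(C$_\gamma$)} holds.
\end{Lem}
\begin{proof}
Let $\eta = \sum d_i \otimes m_i$ be as in (C$_\gamma$).  By
\eqref{Etails},
\[
D(H) \otimes \bigl(B_{\alpha+1}(z)/B_\alpha(z)\bigr) =
\bigoplus_y D(H) \otimes_{D(H_y)} \bigl(D(H_y) \otimes
T_\alpha(y)\bigr),
\]
where $y$ runs through representatives for the $H$-orbits in
$(-\infty,z)$.  Let $\eta_y$ be the components of the image of $\eta$.
Fix $y$ and consider the module of germs
\[
J = V_\gamma(y)/\bigl(B_\gamma(y) + V_\alpha(y)\bigr).
\]
As $\alpha < \gamma$, there is a natural map $T_\alpha(y) \to J$.  Let
$N_y$ be the kernel of the induced map $D(H_y) \otimes T_\alpha(y) \to
D(H_y) \otimes J$.

We claim that $\eta_y \in D(H) \otimes_{D(H_y)} N_y$.  For $m \in
L_\gamma(z)$, let $[m] \in J$ be the class of $m|_{<y}$.  If $m \in
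L_\alpha(z)$, then $[m] = 0$.  If $m \in B_{\alpha+1}(z)$, then $[m]$
is the image of the component of $m$ in $T_\alpha(y)$.  Let $\lambda_0
\colon D(H_y) \otimes J \to D(H_y)$ be $D(H_y)$-linear, and use
$\lambda(m) = \lambda_0(1 \otimes [m])$ in \eqref{ELambda}.  Then
$\Lambda$ kills $L_\alpha(z)$, so $\sum d_i \otimes \Lambda m_i = 0$ in
$D(H) \otimes L^y_\gamma(z)$.  Each $\Lambda m_i$ has finite support,
so (B$_\gamma$) gives $\sum d_i\sigma(\Lambda m_i) = 0$.  This sum is
the value of $1 \otimes \lambda_0$ on the image of $\eta_y$ in $D(H)
\otimes_{D(H_y)} (D(H_y) \otimes J)$.  Since $\lambda_0$ is arbitrary,
that image is zero.  The claim follows, because tensoring over a
division ring is exact.

Next we lift the elements of $N_y$.  Every nonzero ordinal below
$\omega^\gamma$ has a final segment of type $\omega^{\gamma'}$ with
$\gamma' < \gamma$.  Therefore
\[
J = \varinjlim_{\alpha \le \gamma' < \gamma}
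L_{\gamma'}(y)/\bigl(B_{\gamma'}(y) + V_\alpha(y)\bigr).
\]
Take an element of $N_y$ and lift it to $\xi \in D(H_y) \otimes
L_\alpha(y)$.  Change $\xi$ by a suitable element from $D(H_y) \otimes
V_\alpha(y)$.  Then for some $\gamma'$ with $\alpha \le \gamma' <
\gamma$, the image of $\xi$ in $D(H_y) \otimes L_{\gamma'}(y)$ comes
from $D(H_y) \otimes B_{\gamma'}(y)$.  By Lemma \ref{Ldescent} for
$\gamma'$, it comes from some $\xi' \in D(H_y) \otimes B_\alpha(y)$.
Then $\zeta = \xi - \xi'$ lifts the same element of $N_y$, and it
vanishes in $D(H_y) \otimes L_{\gamma'}(y)$.

Subtracting from $\eta$ a suitable $D(H)$-linear combination of such
elements $\zeta$, we make all the $\eta_y$ zero.  By right exactness,
what is left comes from $D(H) \otimes B_\alpha(z)$.
\end{proof}

Lemmas \ref{LA}, \ref{LB} and \ref{LC}, taken in this order, complete
the induction.  All we shall need from it is the following.

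\begin{Lem} \label{Lapprox}
Let $\beta \ge 1$.  Given finitely many conditions on $V_\beta$, there
is a $\C G$-linear map $\mu \colon V_\beta \to U(G)$ which extends
$\sigma$ and satisfies them.
\end{Lem}
\begin{proof}
The map $\sigma$ is $\beta$-admissible by (B$_\gamma$) for $\gamma <
\beta$, and it satisfies every condition on $V_1$.  Apply (A$_\beta$).
\end{proof}

We can now construct the local ring.  Let $\cB$ be the set of $u \in
\cU$ such that for every $y$ there is an $x$ with $u \in F(x,y)$.  Call
$u$ \emph{flat} if there is an $x$ such that $u \in F(x,y)$ for all
$y$.  By Lemma \ref{LF}, $\cB$ is a ring containing $\C G$, and the
flat elements form a proper two-sided ideal of $\cB$.  Let $1_x \in
S^x$ be the series with support $\{x\}$ and value $1$ there.

\begin{Lem} \label{Ltransfer}
Let $A$ be a square matrix over $\C G$ which is invertible over $\cB$.
Let $b$ be a matrix and $c$ a row over $\C G$, and put $f = cA^{-1}b$.
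Let $w$ and $m$ be columns over $S^z$ with $Aw = bm$.
\begin{enumerate}[\normalfont (i)]
\item Suppose the entries of $f$ lie in $E(x,y) + F(x,y)$.  Suppose
also that $m = m_0 + m'$ and $cw = n_0 + n'$, where $m_0$ and $n_0$
have finite support, $m' > x$ and $n' > y$.  Then $f\sigma(m_0) -
\sigma(n_0) \in F(z,y)$.
\item If the entries of $A^{-1}b$ lie in $F(x,y)$ and $m > x$, then $w
> y$.  In particular $A$ is injective on columns over $S^z$.
\item Suppose $b$ is a column and $m = 1_z$.  If $cw = 0$, then $f \in
F(z,y)$ for all $y$.  Otherwise $f$ has a leading term at $z$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) Choose $t' \ge y$ so that the entries of $cA^{-1}$ lie in
$F(t',y)$.  For large $t$, the truncations $\tilde w = w|_{\le t}$ and
$\tilde m = m'|_{\le t}$ satisfy
\[
A\tilde w = bm_0 + b\tilde m + r, \qquad c\tilde w = n_0 + \tilde n,
\]
with $r > t'$ and $\tilde n > y$.  All these series are bounded, so
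they lie in some $V^z_\beta$.  For $\mu$ as in Lemma \ref{Lapprox} we
get
\[
f\sigma(m_0) - \sigma(n_0) = \mu(\tilde n) - f\mu(\tilde m) -
cA^{-1}\mu(r).
\]
We may choose $\mu$ so that the entries of $\mu(\tilde n)$, $\mu(\tilde
m)$ and $\mu(r)$ are arbitrarily close to $F(z,y)$, $F(z,x)$ and
$F(z,t')$ respectively.  The right side is then arbitrarily close to
the closed set $F(z,y)$, while the left side does not depend on $\mu$.

(ii) Suppose some entry of $w$ has least support point $y_1 \le y$.
Let $c$ pick out this entry, and apply (i) with $m_0 = 0$ and $y_1$ in
place of $y$.  We find that the value of the entry at $y_1$ lies in
$E(z,y_1) \cap F(z,y_1) = 0$, a contradiction.  For injectivity take $b
= 0$ and $m = 0$.

(iii) Since $f \in \cB$, we can apply (i) for any $y$, with $m' = 0$
and $x$ large.  If $cw = 0$, take $n_0 = 0$.  Otherwise let $y$ be the
least support point of $cw$, and let $n_0$ be the term of $cw$ at $y$.
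\end{proof}

Let $\Sigma$ be the set of square matrices $A$ over $\C G$ which are
invertible over $\cB$ and have the following property.  There is $x_0
\in \R$ such that for every $z$, every column $n > x_0$ over $S^z$ has
the form $Aw$ with $w$ a column over $S^z$.  By Lemma
\ref{Ltransfer}(ii), given $y$ we have $w > y$ as soon as the support
of $n$ begins far enough to the right, uniformly in $z$.  It follows by
back substitution that a block triangular matrix over $\C G$ with
diagonal blocks in $\Sigma$ lies in $\Sigma$.  Hence
\[
\cO = \{ cA^{-1}b \mid A \in \Sigma,\ c \text{ a row and } b
\text{ a column over } \C G \}
\]
is a subring of $\cB$ containing $\C G$.  It lies in $U(G)$, because a
square matrix over the regular ring $U(G)$ is either invertible or a
zero divisor.

\begin{Lem} \label{Llocal}
If $f \in \cO$ is not flat, then $f$ is invertible in $\cO$.
\end{Lem}
\begin{proof}
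Write $f = cA^{-1}b$ with $A \in \Sigma$, and let $x_0$ be as above.
Choose $x_1$ so that $m > x_1$ implies $bm > x_0$.  For $m \in S^z$
with $m > x_1$, put $\hat f(m) = cw$, where $w$ is the unique solution
of $Aw = bm$.  The map $\hat f$ is additive.

Apply Lemma \ref{Ltransfer}(iii) to $1_x$.  As $f$ is not flat, it has
a leading term $\ell_x$ at every $x > x_1$.  By Lemma \ref{Llead},
$\rho = \rho_f$ is strictly increasing and continuous on
$(x_1,\infty)$.  It tends to infinity because $f \in \cB$.  After
increasing $x_1$, we may therefore assume that $\rho$ maps
$(x_1,\infty)$ bijectively onto some interval $(y_1,\infty)$.  Lemma
\ref{Llead} also gives $f^{-1} \in F(y,x)$ whenever $x > x_1$ and $y >
\rho(x)$.  So $f^{-1} \in \cB$.

Let $m \in S^z$ have least support point $x > x_1$, and put $n = \hat
f(m)$.  We claim that
\begin{equation} \label{Egraded}
\min \supp n = \rho(x), \qquad n(\rho(x)) = \ell_x\,m(x).
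\end{equation}
Use Lemma \ref{Ltransfer}(i), with $m_0$ the term of $m$ at $x$.  If
$n$ had least support point $y < \rho(x)$, then $f \in F(x,y)$, and we
would get $n(y) \in E(z,y) \cap F(z,y) = 0$.  So we may apply that
lemma with $y = \rho(x)$.  It gives $\ell_xm(x) - n(y) \in E(z,y) \cap
F(z,y) = 0$, which proves the claim.

A standard argument now shows that every $n \in S^z$ with $n > y_1$ is
a value of $\hat f$.  Consider the series $m > x_1$ such that $n - \hat
f(m) > \rho(x)$ for all $x \in \supp m$, ordered by being an initial
segment.  The zero series is one of them.  If $m$ is a proper initial
segment of another such series, whose next support point is $x$, then
$n - \hat f(m)$ has least support point $\rho(x)$ by \eqref{Egraded}.
Using \eqref{Egraded} again, the union of a chain is also such a
series.  So there is a maximal one, $m$.  Suppose $n - \hat f(m)$ is
nonzero, with least support point $\rho(x)$ and value $v$ there.  Then
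we can enlarge $m$ by the term $\ell_x^{-1}v$ at $x$, contrary to
maximality.  Hence $\hat f(m) = n$.

Finally consider
\[
A' = \begin{pmatrix} A & b \\ c & 0 \end{pmatrix}.
\]
It is invertible over $\cB$, and the last entry of its inverse is
$-f^{-1}$.  Let $(n_1,n_2)$ be a column over $S^z$ whose support begins
far enough to the right.  Solve $Aw_1 = n_1$.  By Lemma
\ref{Ltransfer}(ii) we have $cw_1 - n_2 > y_1$.  So there are $m$ and
$w_2$ with $Aw_2 = bm$ and $cw_2 = cw_1 - n_2$.  Then $A'$ sends
$(w_1 - w_2, m)$ to $(n_1,n_2)$.  None of the bounds used depends on
$z$.  Thus $A' \in \Sigma$ and $f^{-1} \in \cO$.
\end{proof}

It follows that $\cO$ is a local ring whose maximal ideal consists of
its flat elements.  We define $K(G)$ to be its residue division ring.

\begin{proof}[Proof of Theorem \ref{Tmain}]
First suppose that $G$ is countable and $k = \C$.  Let $0 \ne a = \sum
a_gg \in \C G$ and $x \in \R$, and let $y$ be the least of the points
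$gx$ with $a_g \ne 0$.  The sum of the terms with $gx = y$ is a leading
term for $a$ at $x$.  So $a \notin F(x,y)$ by Lemma \ref{Llead}.  As
$x$ is arbitrary, $a$ is not flat.  Thus $\C G$ embeds in $K(G)$.

In general, $kG$ is the directed union of the rings $k_0G_0$, where
$k_0$ is a finitely generated subfield and $G_0$ is a finitely
generated subgroup.  Each $k_0$ embeds in $\C$, so each $k_0G_0$ embeds
in a division ring.  Hence $kG$ embeds in an ultraproduct of division
rings, which is again a division ring.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cmain}]
Let $H$ be a nontrivial finitely generated subgroup of $G$ which fixes
a point.  Its fixed set is closed, nonempty and different from $\R$, so
some component of the complement has a finite endpoint $z$.  The germs
of $H$ at $z$, on the side of this component, form a nontrivial group.
Extending these germs by reflection in $z$ embeds this group in the
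group of Theorem \ref{Tthurston}.  Therefore $H$ maps onto $\Z$.  So
the point stabilizers are locally indicable, and Theorem \ref{Tmain}
applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmain}]
Suppose $A$ is invertible over $K(G)$.  Since $\cO$ is local, $A$ is
invertible over $\cO \subseteq \cB \cap U(G)$.  So it is injective on
$L^2(G)^n$, and it is injective on $(S^z)^n$ by Lemma
\ref{Ltransfer}(ii).

Now suppose $A$ is not invertible over $K(G)$.  Then there is a column
$u$ over $\cO$, not all of whose entries are flat, such that the
entries of $Au$ are flat.  Using a direct sum, write $u = CA_0^{-1}b$
with $A_0 \in \Sigma$, where $C$ is a matrix and $b$ a column over $\C
G$.  The orbit $Gz$ is unbounded above, since otherwise its supremum
would be fixed by $G$.  Choose $x = gz$ so large that $A_0w = b1_x$ has
a solution $w$ over $S^x$, and that the entries of $Au$ lie in $F(x,y)$
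for all $y$.  By Lemmas \ref{Ltransfer}(iii) and \ref{Llead}, we have
$Cw \ne 0$ and $ACw = 0$.  Right multiplication by $g$ is an
isomorphism $S^x \to S^z$ of $\C G$-modules.  So $A$ is not injective
on $(S^z)^n$.
\end{proof}

\end{document}
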